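\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Energy anomaly for 3D Vlasov-Poisson]{Failure of energy conservation for the 3D gravitational Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conservation of energy for finite-energy solutions of the Vlasov-Poisson equation, a problem which goes back to DiPerna and Lions. In one dimension, conservative measure solutions have been derived from quantum many-body dynamics for both signs of the force. We prove that in three dimensions the answer is negative for the attractive force. We construct a smooth, spherically symmetric datum, lying in $L^p$ for all $1\le p<9/7$, and a global renormalized solution with bounded kinetic and potential energies whose total energy jumps from a negative to a positive value in finite time. No spherically symmetric Lagrangian solution with this datum satisfies even the energy inequality. The exponent $9/7$ is sharp for the energy inequality of limits of smooth solutions. The proof passes a fixed amount of binding energy through an infinite sequence of thin shells whose masses tend to zero.
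\end{abstract}
\keywords{Vlasov-Poisson Equation, Conservation of Energy, Renormalized Solution, Lagrangian Solution, Energy Cascade}
\maketitle
\tableofcontents

\section{Introduction}

The phase space density $f(t,x,\xi)\ge0$ of a collisionless gas in $\R^3$ evolves by the Vlasov-Poisson equation
\begin{equation}\label{VP}
\left\{
\begin{aligned}
&\pa_tf+\xi\cdot\nabla_xf+E\cdot\nabla_\xi f=0,\\
&E=\kappa\frac{x}{|x|^3}*\rho,\qquad \rho=\int_{\R^3}f\,d\xi,\\
&f(0)=f_0,
\end{aligned}
\right.
\end{equation}
where $\kappa=1$ for a plasma and $\kappa=-1$ for a stellar system. Smooth compactly supported solutions conserve the energy $\cE=\cK+\kappa\cP$, where
\[
\cK(f)=\frac12\iint|\xi|^2f\,dxd\xi,\qquad \cP(f)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dxdy .
\]

The existence theory reaches much further than this class. DiPerna and Lions \cite{DL88a,DL88b} introduced renormalized solutions, which make sense for unbounded densities, and asked whether weak solutions obey the conservation laws. Ambrosio, Colombo and Figalli \cite{ACF17} proved that in three dimensions a renormalized solution is transported by a global flow as soon as $\cK$ and $\cP$ are integrable in time. They pointed out that the conservation of energy remains open for such solutions.

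In one dimension, Chen, Shen, Zhang and Zhang \cite{CSZZ24} gave a positive answer, for both signs, for the measure solutions which they derive from quantum many-body dynamics. There the field is bounded by the total mass. In three dimensions an arbitrarily small mass can hold a unit amount of binding energy. Our goal is to show that the dynamics can really hand its energy to smaller and smaller masses, until the energy is carried by no mass at all. The notions of solution are recalled in Appendix \ref{app}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\kappa=-1$ and $\eta\in(0,1)$. There exist a time $T\in(0,\eta)$ and a spherically symmetric datum $0\le f_0\in C^\infty(\R^6)$ with
\[
\iint f_0\le\eta,\qquad \iint(|x|^2+|\xi|^2)f_0<\infty,\qquad |\cE(f_0)+1|\le\eta,
\]
and with $f_0\in L^p$ for all $1\le p<9/7$, such that the following hold.
\begin{enumerate}
\item Equation \eqref{VP} has a global spherically symmetric solution $f$ which is distributional, renormalized and Lagrangian. It belongs to $C([0,\infty);L^p)$ for all $1\le p<9/7$, is smooth on $[0,T)\times\R^6$, and conserves mass and momentum. It satisfies $\sup_{t\ge0}\big(\cK(f(t))+\cP(f(t))\big)<\infty$ and
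\begin{equation}\label{jump}
\cE(f(t))=\cE(f_0)<0\quad(0\le t<T),\qquad \cE(f(t))>0\quad(t\ge T).
\end{equation}
\item There are smooth compactly supported solutions $f^n$ such that $f^n(t)\to f(t)$ in $L^p$ for all $t\ge0$ and $1\le p<9/7$, and such that $\cK(f^n(0))\to\cK(f_0)$ and $\cP(f^n(0))\to\cP(f_0)$.
\item Every spherically symmetric Lagrangian solution with datum $f_0$ equals $f$ on $[0,T)$ and has positive energy at every time $t\ge T$.
\end{enumerate}
\end{theorem}

The next statement shows the role of the exponent and of the sign. Its first part is the classical lower semicontinuity argument, and its second part is elementary.

\begin{theorem}\label{thm:positive}
\begin{enumerate}
\item Let $\kappa=-1$. Let $f^n\ge0$ be smooth compactly supported solutions with $f^n(0)\to f_0$ in $L^1\cap L^{9/7}$ and $\cK(f^n(0))\to\cK(f_0)<\infty$. If $f^n(t)\to f(t)$ narrowly, then $\cE(f(t))\le\cE(f_0)$.
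\item Let $\kappa=1$. A spherically symmetric Lagrangian solution with $\cE(f_0)<\infty$ satisfies $\cE(f(t))=\cE(f_0)$ whenever $\cK(f(t))<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}[Non-existence of conservative solutions]
By part (3) of Theorem \ref{thm:main}, the anomaly is not the result of a bad choice among several symmetric solutions. In view of \cite{ACF17}, it applies to every symmetric renormalized solution with time-integrable kinetic and potential energies. By part (2), it also appears in the usual construction of weak solutions by approximation.
\end{remark}

\begin{remark}[Loss of energy]
For $T_1>T$, the function $f(T_1-t,x,-\xi)$ is a solution on $[0,T_1]$ whose energy drops from a positive to a negative value.
\end{remark}

\begin{remark}[What is not proved]
We do not treat the repulsive case without symmetry, nor non-symmetric solutions with the datum $f_0$. The exponent $9/7$ is shown to be sharp for the energy inequality only. We make no claim about equality when $p\ge9/7$.
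\end{remark}

Global classical solutions of \eqref{VP} were obtained in \cite{LP91,Pf92}, and global weak solutions in \cite{Ar75,HH84}; see the survey \cite{Re07}. One-dimensional measure solutions and their quantum origin were studied in \cite{ZM94,ZZM02} before \cite{CSZZ24}. On the positive side of the conservation problem, there are the regularity criteria of Onsager type in \cite{BBN20}, and the recent work of Wang \cite{Wa26} on energy-conserving weak solutions at the finite-energy level. We are not aware of an earlier finite-energy renormalized solution of \eqref{VP} whose energy is not constant.

Several of the ideas below have a history. The model of crossing spherical shells is due to H\'enon \cite{He64}. The exchange of energy between two shells, and the ejection of one of them, were studied in the physics literature \cite{BBB02,MY97}. A cluster which evaporates and shrinks at constant energy is a classical picture in collisional stellar dynamics \cite{Sp40}. Infinitely many encounters in finite time also underlie the non-collision singularities of the $N$-body problem \cite{Xi92}. For the homogeneous Boltzmann equation, solutions with increasing energy were built in \cite{LW02}.

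To realize such a cascade in the collisionless equation \eqref{VP}, we have to solve three problems.
\begin{enumerate}
\item The transfer must be almost lossless. Infinitely many shells come in and go out, and their kinetic energies have to be summable.
\item The shells must be functions in $L^p$. Each has to stay thin for a growing number of periods, and it must not inherit the thickness of its predecessor.
\item All shells must be present at time zero. On its way in, each shell crosses the shells ejected before, so its initial state is determined by a problem with conditions at different times.
\end{enumerate}

\subsection{Outline of the Proof of the Main Theorem}

We proceed in five steps.

\smallskip\noindent\textbf{Step 1. An exchange between two shells.}
In Section \ref{sec:two} we study two infinitely thin shells of masses $1$ and $\la\ll1$. The heavy one is bound with energy $-1$, and the light one falls in with energy $0$. If the heavy shell grazes the light one at its pericenter, it leaves with energy $0$, and the light shell stays behind with energy $-1$. Up to scaling, this is the initial situation again.

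\smallskip\noindent\textbf{Step 2. Estimates for thin shells.}
In Section \ref{sec:thin} we show that self-gravity keeps a smooth shell thin for polynomially long times, and also through transversal crossings. The estimate does not depend on the thickness of the shell which is crossed.

\smallskip\noindent\textbf{Step 3. The cascade.}
In Section \ref{sec:cascade} we iterate the exchange with masses $\la^k$. The $k$-th shell is created with relative thickness $e^{-\sqrt k}$. Its successor is timed so that it leaves with energy $k^{-2}$. The whole process takes a finite time $T$.

\smallskip\noindent\textbf{Step 4. Gluing.}
Matter does not feel what lies outside it, so the cascade is not affected by the distant shells. In Section \ref{sec:glue} we find their motion by a fixed point argument, for finitely many shells.

\smallskip\noindent\textbf{Step 5. The limit and its energy.}
In Section \ref{sec:limit} we let the number of shells tend to infinity. At time $T$ every shell has been ejected, and the energy is positive.

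\smallskip
Theorem \ref{thm:positive} is proved in Section \ref{sec:positive}. Before that section, we always take $\kappa=-1$.

\section{Preliminary Reduction: Spherical Shells}\label{sec:prelim}

For $x\neq0$ put $r=|x|$, $u=x\cdot\xi/r$ and $\ell=|x\wedge\xi|$. A spherically symmetric density is a function of $(r,u,\ell)$, and $dxd\xi=8\pi^2\ell\,dr\,du\,d\ell$ on such functions. Its \emph{mass function} is $m(t,r)=\iint_{|x|<r}f\,dxd\xi$. By Newton's theorem $E=-m\,x/r^3$. Along characteristics $\ell$ is constant and
\begin{equation}\label{char}
\dot r=u,\qquad \ddot r=\frac{\ell^2}{r^3}-\frac{m(t,r)}{r^2}.
\end{equation}
Moreover,
\begin{gather}
\cK(f)=\frac12\iint\Big(u^2+\frac{\ell^2}{r^2}\Big)f,\qquad \cP(f)=\iint\frac{m}{r}\,f,\label{KP}\\
\pa_rm=4\pi r^2\rho,\qquad \pa_tm=-4\pi r^2\int uf\,d\xi.\label{dm}
\end{gather}

A \emph{shell} is a non-negative, smooth, compactly supported, spherically symmetric density with $\ell>0$ on its support. We call the characteristics in its support its \emph{particles}. A finite sum of shells launches a global smooth solution, in which each summand is transported by the common flow. By \eqref{char}, shells which lie inside all the others solve \eqref{VP} by themselves.

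For $\mu>0$, equation \eqref{VP} is invariant under
\begin{equation}\label{scaling}
f\longmapsto\mu^{-7/2}f(\mu^{-5/2}t,\mu^{-2}x,\mu^{1/2}\xi).
\end{equation}
This multiplies masses by $\mu$, lengths by $\mu^2$, times by $\mu^{5/2}$, velocities by $\mu^{-1/2}$ and $\ell$ by $\mu^{3/2}$. It leaves $\cK$, $\cP$ and the $L^{9/7}$ norm unchanged.

\begin{lemma}\label{lem:compare}
Let $f$ be a smooth solution on $[0,\tau]$ which is a finite sum of shells. To almost every particle $r(t)$ of $f$ attach a trajectory $\tilde r(t)$ with the same weight and the same $\ell$. Assume that these trajectories solve \eqref{char} with their own mass function $\tilde m$. If $|\tilde r-r|+|\dot{\tilde r}-\dot r|\le\ve$ at time $0$, with $\ve\ge0$ small, then $|\tilde r-r|+|\dot{\tilde r}-\dot r|\le C\ve$ on $[0,\tau]$. The constant depends only on $f$ and $\tau$.
\end{lemma}

\begin{proof}
Let $d(t)$ be the essential supremum of $|\tilde r-r|$, and let $r\ge2r_*>0$ on the support of $f$. While $d\le r_*$, all accelerations are bounded, so $d$ is continuous. We have $m(t,s-d)\le\tilde m(t,s)\le m(t,s+d)$ for all $s$, and $m$ is Lipschitz. Hence $|\ddot{\tilde r}-\ddot r|\le Cd$, and Gronwall's inequality concludes the proof.
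\end{proof}

\section{Exchange of Binding Energy between Two Shells}\label{sec:two}

In this section we study two infinitely thin shells $A$ and $B$, with radii $a$ and $b$, masses $1$ and $\la$, and angular momenta $\ell_0$ and $\la^{3/2}\ell_0$, where
\[
\ell_0=\la/2 .
\]
Thus $B$ is a copy of $A$ under \eqref{scaling}. On average a shell feels half of its own mass, so the equations are
\begin{equation}\label{ode}
\ddot a=\frac{\ell_0^2}{a^3}-\frac{\frac12+\la\one_{b<a}}{a^2},\qquad
\ddot b=\frac{\la^3\ell_0^2}{b^3}-\frac{\frac\la2+\one_{a<b}}{b^2}.
\end{equation}
A \emph{crossing} is a time at which $a=b$. It is \emph{transversal} if $\dot a\ne\dot b$. Between crossings both shells follow Kepler orbits, and the energies
\begin{equation}\label{eAeB}
e_A=\frac{\dot a^2}2+\frac{\ell_0^2}{2a^2}-\frac{\frac12+\la\one_{b<a}}{a},\qquad
e_B=\la\Big(\frac{\dot b^2}2+\frac{\la^3\ell_0^2}{2b^2}-\frac{\frac\la2+\one_{a<b}}{b}\Big)
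\end{equation}
are constant. Their sum is also preserved at crossings.

Let $a_+<1/2$ be the apocenter of the orbit of $A$ alone with $e_A=-1$. For $\sigma>1/2$, let $(a_\sigma,b_\sigma)$ be the solution with
\[
a(0)=a_+,\quad \dot a(0)=0,\quad b(0)=\sigma,\quad \dot b(0)<0,\quad e_B(0)=0 .
\]

\begin{lemma}\label{lem:two}
If $\la$ is small enough, there are $1/2<\sigma_0<\sigma_1$ with the following properties.
\begin{enumerate}
\item For $\sigma\in[\sigma_0,\sigma_1]$ there are exactly three crossings in $[0,1]$, all transversal.
\item For these $\sigma$ we have $b_\sigma(1)\le\la^2<a_\sigma(1)$ and $\dot a_\sigma(1)>0$.
\item The values of $e_A(1)$ at $\sigma_0$ and at $\sigma_1$ are non-zero and have opposite signs.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\la\to0$ and is uniform in $\sigma$.

\textbf{Step 1. The first crossing.}
Consider first the limit $\la=0$. Then $\ddot a_0=-1/(2a_0^2)$, $a_0(0)=1/2$ and $\dot a_0(0)=0$. The function $a_0$ is strictly concave and vanishes at $t_0=\pi/(4\sqrt2)<1$. Before the first crossing,
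\[
\frac d{dt}a_0^{3/2}=-\frac32\sqrt{1-2a_0},\qquad \frac d{dt}b_0^{3/2}=-\frac3{\sqrt2}.
\]
Hence each $t_1\in(0,t_0)$ is the time of the first crossing for exactly one $\sigma>1/2$, which increases with $t_1$. This crossing is transversal. Afterwards $b_0$ moves with the constant speed $(2/a_0(t_1))^{1/2}$. It reaches the origin earlier than $a_0$ by the time
\[
G(t_1)=t_0-t_1-a_0(t_1)^{3/2}/\sqrt2 .
\]
We have $G(0)=t_0-\frac14>0$, $G(t_0)=0$ and $G'(t_0-)=\frac3{2\sqrt2}-1>0$. So we can fix $0<t_-<t_+<t_0$ with $G(t_-)>0>G(t_+)$. We restrict $\sigma$ to the corresponding compact interval.

For small $\la$ the first crossing is transversal and occurs at a time $t_1+o(1)$ and a radius $r_1=a_0(t_1)+o(1)$. Just after it, $e_B=\la/r_1$ and $e_A=-1-\la/r_1$. Let $\bar a,\bar b$ be the Kepler orbits which start there, continued regardless of later crossings. The pericenter of $\bar a$ is $r_p=\frac{\la^2}4(1+O(\la))$, and
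\begin{equation}\label{speeds}
\dot{\bar a}^2=\Big(1-\frac{r_p}{\bar a}\Big)\Big(2e_A+\frac{\ell_0^2}{r_p\bar a}\Big),\qquad
\dot{\bar b}^2=\frac2{r_1}+\frac\la{\bar b}-\frac{\la^3\ell_0^2}{\bar b^2},
\end{equation}
where $\ell_0^2/r_p=1+2\la+2e_Ar_p\ge1$. The pericenter of $\bar b$ is $O(\la^4)$. Let $t_p$ be the first time at which $\bar a=r_p$. Let $t_*$ be the time at which $\bar b$ passes the radius $r_p$ outwards. Integrating \eqref{speeds} gives $t_p=t_0+o(1)$ and $t_p-t_*=G(t_1)+o(1)$.

Thus $\Theta=\la^{-7/2}(t_p-t_*)$ is a continuous function of $\sigma$ which takes large values of both signs. We choose $[\sigma_0,\sigma_1]$ so that on this interval
\[
v:=(4+32\Theta)^{1/2}\in[\tfrac14,\tfrac34],
\]
and so that $v$ takes the two extreme values at the two endpoints.

\textbf{Step 2. The grazing.}
Write $t=t_p+\la^{7/2}s$ with $|s|\le2$, and write $a=r_p+\la^3y_a$, $b=r_p+\la^3y_b$. In these variables the orbits $\bar a$ and $\bar b$ are $4s^2+o(1)$ and $2(s+\Theta)+o(1)$ in $C^1$. In particular $\bar b<\bar a$ at $s=-2$. We check in Step 3 that there is no further crossing before this time, so that $(a,b)=(\bar a,\bar b)$ up to $s=-2$.

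For bounded $y_a,y_b$, the system \eqref{ode} reads
\[
y_a''=8+o(1),\qquad y_b''=-16\,\one_{y_a<y_b}+o(1).
\]
The difference $z=y_b-y_a$ starts as $2\Theta+2s-4s^2+o(1)$. It reaches zero at $s=(2-v)/8+o(1)$, with velocity $v+o(1)$. Then $z''=-24+o(1)$, so $z$ returns to zero after the time $v/12+o(1)$, with velocity $-v+o(1)$. It stays negative from then until $s=2$. Therefore $y_b'(2)=2-\frac43v+o(1)$, and at $s=2$
\[
e_B=\tfrac12\big(2-\tfrac43v\big)^2-2+o(1),\qquad e_A=-1-e_B .
\]
As $v$ runs over $[\frac14,\frac34]$, the leading term of $e_A$ increases from $-\frac7{18}$ to $\frac12$. In particular $e_A\ge-\frac12$ and $e_B\le-\frac12$.

\textbf{Step 3. No other crossings.}
Put $r_0=a_0(t_+)/20$. Since $\Theta$ is bounded, $G(t_1)=o(1)$. So, while $\bar a\ge r_0$, the orbit $\bar b$ is $C^1$-close to the chord which joins $(t_1,a_0(t_1))$ to $(t_0,0)$. By the strict concavity of $a_0$, there is no second crossing in this range.

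At a common radius $r\in[r_p+15\la^3,r_0]$, \eqref{speeds} gives
\begin{equation}\label{faster}
r\dot{\bar a}^2\ge\frac12\Big(1-\frac{r_p}r\Big)>\la+\frac{2r}{r_1}\ge r\dot{\bar b}^2 .
\end{equation}
For the strict inequality, the two sides are $\ge14\la$ and $\le2\la$ when $r\le2r_p$. They are $\ge\frac14$ and $\le\la+\frac18$ when $r\ge2r_p$. If there were a crossing in this range before $s=-2$, then $\dot{\bar a}\ge\dot{\bar b}$ at the last one. Since $\dot{\bar a}<0$, this contradicts \eqref{faster}.

After $s=2$, the new orbit of $A$ has the pericenter $r_p+o(\la^3)$. Since $e_B\le-\frac12$, the new orbit of $B$ satisfies $b\le\la^2$ and $b\dot b^2\le\la$. Thus \eqref{faster} holds for the new orbits, and $B$ cannot catch up with $A$ while $A$ moves outwards. If $e_A\ge0$, then $A$ moves outwards forever. Otherwise it does so for the time $\pi(\frac12+\la)(2|e_A|)^{-3/2}>1$ after its pericenter. It passes the radius $\la^2$ at the time $t_0+o(1)$. This proves (1)--(3).
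\end{proof}

From now on $\la\le1/100$, $\sigma_0$ and $\sigma_1$ are fixed as in Lemma \ref{lem:two}. All constants may depend on them.

\section{Uniform Estimates for Thin Shells}\label{sec:thin}

In this section a shell $g$ has mass $\mu$ and a reference angular momentum $\ell_*$, where $(\mu,\ell_*)$ is $(1,\ell_0)$ or $(\la,\la^{3/2}\ell_0)$. We write $\av\cdot$ for the average with respect to $g/\mu$. The \emph{center} of $g$ is $Y=\av r$, so that $\dot Y=\av u$. We call $g$ \emph{$\delta$-thin} if
\[
|r-Y|+|u-\dot Y|+|\ell-\ell_*|\le\delta\quad\text{on its support.}
\]
The particles of $g$ obey
\begin{equation}\label{shell}
\ddot r=\frac{\ell^2}{r^3}-\frac{M(t,r)+\mu F(t,r)}{r^2},
\end{equation}
where $\mu F$ is the mass function of $g$, and $0\le M\le1$ is that of the other matter. When the other matter lies entirely inside or outside $g$, the function $M$ is a constant on $g$. We then define the \emph{Kepler energy}
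\[
e=\mu\Big(\frac{\dot Y^2}2+\frac{\ell_*^2}{2Y^2}-\frac{M+\mu/2}Y\Big),
\]
in agreement with \eqref{eAeB}.

\begin{lemma}\label{lem:thin}
Let $C_0\ge1$, and let $g$ solve \eqref{shell} on $[0,\tau]$ and be $\delta$-thin at time $0$.
\begin{enumerate}
\item Assume that the other matter stays entirely inside or outside $g$, with $M$ constant. Assume that $|e(0)|\le C_0$ and $\tau,Y(0)\le\Lambda$, where $\Lambda\ge2$. There is $N_0=N_0(C_0)$ such that, if $\delta\le\Lambda^{-N_0}$, then $g$ stays $\delta^{1/6}$-thin and
\[
|e(t)-e(0)|+\Big|\ddot Y-\frac{\ell_*^2}{Y^3}+\frac{M+\mu/2}{Y^2}\Big|\le\delta^{1/6}.
\]
\item Assume that $\tau\le1$, $C_0^{-1}\le Y\le C_0$, $|\dot Y|\le C_0$, and
\begin{equation}\label{trans}
\int_0^\tau\big[M(t,Y+d)-M(t,Y-d)\big]\,dt\le C_0d\qquad\text{for all }d>0 .
\end{equation}
There is $\gamma=\gamma(C_0)\in(0,1)$ such that $g$ stays $\delta^\gamma$-thin, if $\delta$ is small in terms of $C_0$.
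\end{enumerate}
The same holds backwards in time.
\end{lemma}

\begin{proof}
Put $y=r-Y$ and $\omega(t)=M(t,Y+d)-M(t,Y-d)$ with $d=\sup|y|$. In case (1) we put $\omega=0$. We argue by continuity, and assume that $|y|\le Y/2$ and, in case (1), that $|e|\le C_0+1$. The last bound gives $Y\ge c$ and $|\dot Y|\le C$, hence $Y\le C\Lambda$.

Since $\av{F(t,r)}=\frac12$, we obtain from \eqref{shell}
\begin{align}
\ddot Y&=\frac{\ell_*^2}{Y^3}-\frac{M(t,Y)+\mu/2}{Y^2}+O(\delta+\av{|y|}+\omega),\label{center}\\
\ddot y&=-\frac\mu{Y^2}\Big(F-\frac12\Big)+O(\delta+|y|+\av{|y|}+\omega).\notag
\end{align}
We remove the factor $Y^{-2}$ by a time-dependent rescaling, a standard device for \eqref{VP}; see \cite{DR01}. Let $\alpha=Y^{2/3}$, $\zeta=y/\alpha$ and $ds=\alpha^{-2}dt$, and let a prime denote $d/ds$. Then $\zeta'=\alpha\dot y-\dot\alpha y$ and $\zeta''=\alpha^3\ddot y-\alpha^2\ddot\alpha y$. Hence
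\[
\zeta''=-\pa_\zeta\phi+h,\qquad |h|\le Q(\delta+|\zeta|+\av{|\zeta|}+\omega).
\]
Here $\phi(s,\zeta)=\frac\mu2\av{|\zeta-\tilde\zeta|}$, with the average taken over $\tilde\zeta$, so that $\pa_\zeta\phi=\mu(F-\frac12)$. The letter $Q$ denotes a quantity bounded by $\Lambda^C$ in case (1), and by $C$ in case (2).

Define the energy of a particle, its supremum, and the internal energy of the shell by
\[
H=\tfrac12\zeta'^2+\phi(s,\zeta),\qquad S=\sup H,\qquad J=\av{\tfrac12\zeta'^2+\tfrac12\phi}\le S .
\]
Since $\av\zeta=0$, Jensen's inequality gives $\phi\ge\frac\mu2|\zeta|$. Therefore
\[
|\zeta|\le CS,\qquad |\zeta'|\le C\sqrt S,\qquad \av{|\zeta|}\le CJ,\qquad \av{\zeta^2}\le CSJ .
\]
We also have $S(0)\le Q\delta$ and $|\pa_s\phi|\le\frac\mu2\av{|\zeta'|}$. Differentiation yields
\begin{equation}\label{JH}
J'=\av{h\zeta'},\qquad |H'|\le|h\zeta'|+C\sqrt J .
\end{equation}

In case (1), assume in addition that $J\le\delta^{9/10}$ and $S\le\delta^{2/5}$. Then \eqref{JH} and \eqref{center} give
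\begin{gather*}
|J'|\le Q\sqrt J\,(\delta+\sqrt{SJ}+J)\le Q\delta^{11/10},\\
|H'|\le Q\sqrt S\,(\delta+S)+C\sqrt J\le Q\delta^{9/20},\qquad |\dot e|\le Q\delta^{9/10}.
\end{gather*}
The $s$-interval has length at most $C\Lambda$. Thus $J\le Q\delta$, $S\le Q\delta^{9/20}$ and $|e-e(0)|\le Q\delta^{9/10}$. For large $N_0$ this improves all our assumptions. Finally $|y|+|\dot y|\le Q\sqrt S\le Q\delta^{1/5}$, which together with \eqref{center} proves (1).

In case (2), we first work on a time interval of length $\tau_0$. Let $\bar S$ and $\bar J$ be the running maxima of $S$ and $J$. By \eqref{trans} with $d=C\bar S$, we have $\int\sup|h|\,ds\le C(\delta+\bar S)$. So \eqref{JH} gives
\[
\sqrt{\bar J}\le C(\sqrt\delta+\bar S),\qquad
\bar S\le C\delta+C\tau_0\sqrt{\bar J}+C\sqrt{\bar S}\,(\delta+\bar S).
\]
Hence $\bar S\le C\sqrt\delta+C(\tau_0+\sqrt{\bar S})\bar S$. We choose $\tau_0$ small in terms of $C_0$. By continuity $\bar S\le C\sqrt\delta$, so the shell is $C\delta^{1/4}$-thin. Repeating this $\lceil1/\tau_0\rceil$ times proves (2).
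\end{proof}

We now show that two thin shells follow the exchange of Lemma \ref{lem:two}. It is essential for the iteration that the bound for each shell involves only its own thickness.

\begin{lemma}\label{lem:exchange}
There are $\gamma,\ve_0\in(0,1)$ with the following property. Let $A$ and $B$ be shells of masses $1$ and $\la$, with centers $a$ and $b$, whose sum solves \eqref{VP}. Assume that at time $0$ they are $\delta_A$-thin and $\delta_B$-thin, and that $(a,\dot a,b,\dot b)$ is within $\ve$ of $(a_\sigma,\dot a_\sigma,b_\sigma,\dot b_\sigma)$ for some $\sigma\in[\sigma_0,\sigma_1]$. Assume that $\delta_A,\delta_B\le\ve\le\ve_0$. Then on $[0,1]$ the shells stay $\delta_A^\gamma$-thin and $\delta_B^\gamma$-thin, and
\begin{equation}\label{close}
\|(a,b)-(a_\sigma,b_\sigma)\|_{C^1([0,1])}\le C\ve^\gamma .
\end{equation}
\end{lemma}

\begin{proof}
If a function $z$ on an interval of length at most one satisfies $|z|+|\dot z|\ge c$ and $|\ddot z|\le C$, then
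\begin{equation}\label{level}
\big|\{t:|z(t)|\le d\}\big|\le C'd\qquad\text{for all }d>0 .
\end{equation}
Indeed, cut the interval into pieces of a small fixed length. On each piece, either $|z|$ is bounded below, or $\dot z$ has a fixed sign and $|\dot z|$ is bounded below. Solutions of \eqref{ode} with transversal crossings depend continuously on their data. So by Lemma \ref{lem:two} and compactness, $z=a_\sigma-b_\sigma$ satisfies these hypotheses uniformly in $\sigma$.

Let $\ve_1\ge\ve$ be small, and let $D(t)$ be the running maximum of $|a-a_\sigma|+|b-b_\sigma|$. We work on the maximal interval on which both shells are $\ve_1$-thin and $D$ is at most half the least radius in Lemma \ref{lem:two}. By \eqref{center}, the centers solve \eqref{ode} with an error which is $O(\ve_1)$ when $|a-b|>2\ve_1$, and is always $O(1)$. Outside the set $\{|a_\sigma-b_\sigma|\le2\ve_1+D\}$, we have $|a-b|>2\ve_1$, and the two pairs are in the same order. Hence \eqref{level} gives
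\[
|\dot a-\dot a_\sigma|+|\dot b-\dot b_\sigma|\le C(\ve_1+D(t)).
\]
By Gronwall's inequality, the two pairs are $C\ve_1$-close in $C^1$.

We fix $\ve_1$ small. For each particle $r(t)$ of $A$, the function $z=r-b$ then satisfies the hypotheses of \eqref{level}. Integrating \eqref{level} over these particles gives \eqref{trans} for the shell $B$. In the same way we get \eqref{trans} for $A$. Lemma \ref{lem:thin}(2) shows that the shells are $\delta_A^\gamma$-thin and $\delta_B^\gamma$-thin. For small $\ve_0$, the maximal interval is therefore $[0,1]$. Repeating the estimate with $\ve_1=\ve^\gamma$ gives \eqref{close}.
\end{proof}

At the times $0$ and $1$ the two shells in Lemma \ref{lem:exchange} are separated. By \eqref{KP}, the conserved total energy then equals $e_A+e_B$, up to an error bounded by the thicknesses. Hence
\begin{equation}\label{balance}
e_A(1)+e_B(1)=e_A(0)+e_B(0)+O(\delta_A^\gamma+\delta_B^\gamma).
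\end{equation}

\section{The Energy Cascade}\label{sec:cascade}

In this section we construct the motion near the origin. Set
\[
\mu_k=\la^k,\qquad R_k=\mu_k^2k^9,\qquad w_k=\sqrt2\,\mu_k^{-1/2}k^{-1},\qquad \vartheta_k=\mu_k^{5/2}k^{20}.
\]
The index runs over $k\ge k_0$, where $k_0$ is large. Constants are independent of $k$ and $k_0$. From now on $o(1)$ refers to $k_0\to\infty$ and is uniform in $k$.

\begin{proposition}\label{prop:cascade}
There is a constant $C_1$ such that, for all large $k_0$, there are times $t_k^\pm$ and shells $g_k(t)$, defined for $t_k^-\le t\le t_k^+$, with the following properties. We use the convention $t_{k_0}^-=t_{k_0-1}^+=0$.
\begin{enumerate}
\item $t_{k-1}^++\vartheta_k\le t_{k+1}^-<t_k^+\le t_{k-1}^++2\vartheta_k$.
\item On $[t_{k-1}^+,t_{k+1}^-]$, the shell $g_k$ solves \eqref{VP} and lies in $\{r<R_k\}$. On $[t_{k+1}^-,t_k^+]$, the shells $g_k$ and $g_{k+1}$ are transported by their common field and lie in $\{r\le C_1R_k\}$.
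\item The shell $g_k$ has mass $\mu_k$, and $\|g_k\|_{L^\infty}\le C\mu_k^{-7/2}e^{3\sqrt k}$. On its support,
\[
r\ge c\mu_k^2,\qquad |\xi|\le C\mu_k^{-1/2},\qquad \tfrac12\le\ell/(\mu_k^{3/2}\ell_0)\le\tfrac32 .
\]
\item At the time $t_k^+$, we have $r\ge R_k$ and $u=(1+o(1))w_k$ on $g_k$. At the time $t_{k+1}^-$, we have $r\ge R_k$ and $u=-(1+o(1))w_{k+1}$ on $g_{k+1}$.
\item $\cE(g_{k_0}(0))=-1+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We say that we work in the \emph{units of shell $k$} when we use \eqref{scaling} to make its mass equal to one. Fix an even bump function $\chi\ge0$ supported in $[-\frac13,\frac13]$. New shells have the form
\begin{equation}\label{bump}
c_\delta\,\chi\Big(\frac{r-Y}\delta\Big)\chi\Big(\frac{u-U}\delta\Big)\chi\Big(\frac{\ell-\ell_*}\delta\Big).
\end{equation}
The constant $c_\delta\le C\delta^{-3}$ is fixed by the mass and does not depend on $(Y,U)$. This shell is $\delta$-thin, with center $Y$ and $\dot Y=U$.

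The induction hypothesis is as follows. There is a time $s_k'\in[t_{k-1}^+-\mu_k^{5/2}k^{11},t_{k-1}^+]$ at which shell $k$, in its own units, is $e^{-\gamma\sqrt k/2}$-thin, and its Kepler energy $e_k$ with $M=0$ satisfies
\begin{equation}\label{ek}
|e_k+1|\le\sum_{k_0\le j<k}e^{-\gamma^2\sqrt j/24}=o(1).
\end{equation}
For $k=k_0$ we take $s_k'=0$ and \eqref{bump} with $(Y,U)=(a_+,0)$ and $\delta=e^{-\sqrt{k_0}}$. This gives (5). In the induction step we use the units of shell $k$, except in the formulas for $s_k$, $s'_{k+1}$ and $t^\pm$.

\textbf{Step 1. Waiting.}
Let shell $k$ evolve alone. By Lemma \ref{lem:thin}(1) with $\Lambda=2k^{20}$, it stays $e^{-\gamma\sqrt k/12}$-thin for the time $2k^{20}$. Its energy changes by at most $e^{-\gamma\sqrt k/12}$, and it lies in $\{r\le\frac12+o(1)\}$. The Kepler orbit with energy $-1$ has period $2t_0<2$. So every time interval of length $2$ contains a time at which the center satisfies $(a,\dot a)=(a_+,0)+o(1)$. We choose such a time
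\[
s_k\in t_{k-1}^++\mu_k^{5/2}\,[\,k^{20}+k^{10},\ k^{20}+k^{10}+2\,],
\]
and we put
\[
t_{k+1}^-=s_k-\mu_k^{5/2}k^{10},\qquad t_k^+=s_k+\mu_k^{5/2}k^{10}.
\]
This gives (1). For the rest of the induction step, time is counted from $s_k$.

\textbf{Step 2. Exchange.}
At time $0$ we add shell $k+1$. It is given by \eqref{bump} with mass $\la$, with $\delta=e^{-\sqrt{k+1}}$, with $Y=\sigma\in[\sigma_0,\sigma_1]$, and with $U<0$ chosen so that $e_B(0)=k^{-2}$. We solve \eqref{VP} for the two shells, forwards and backwards in time.

Lemma \ref{lem:exchange} applies with $\ve=o(1)$. The value $e_A(1)$ depends continuously on $\sigma$ by Lemma \ref{lem:compare}. By \eqref{close} and Lemma \ref{lem:two}(3), the number $e_A(1)-k^{-2}$ has opposite signs at $\sigma_0$ and $\sigma_1$. We fix $\sigma$ so that
\[
e_A(1)=k^{-2}.
\]
Then \eqref{balance} gives $e_B(1)=e_k+O(e^{-\gamma^2\sqrt k/12})$. At time $1$, shell $k+1$ lies inside shell $k$ and is $e^{-\gamma\sqrt{k+1}}$-thin. Passing to its own units leaves the energy unchanged and multiplies the thickness by at most $\la^{-2}$. So the induction hypothesis holds for $k+1$, with $s_{k+1}'=s_k+\mu_k^{5/2}$.

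\textbf{Step 3. Departure and arrival.}
We apply Lemma \ref{lem:thin}(1) to both shells on $[1,k^{10}]$, as long as they are separated. The inner one stays in $\{r\le(\frac12+o(1))\la^2\}$. The outer one stays $e^{-c\sqrt k}$-thin, and its center satisfies
\[
\dot a^2=\frac2{k^2}+\frac{1+2\la}a-\frac{\ell_0^2}{a^2}+O(e^{-c\sqrt k}).
\]
By Lemma \ref{lem:two}(2) and \eqref{close}, $a(1)>\la^2$ and $\dot a(1)>0$. Hence
\[
(\sqrt2-o(1))k^{-1}\le\dot a\le C(k^{-1}+a^{-1/2}),
\]
and the shells remain separated. At the time $k^{10}$ we get $\frac65k^9\le a\le Ck^9$, and therefore $\dot a=(\sqrt2+o(1))k^{-1}$.

On $[-k^{10},0]$ we argue in the same way, backwards in time. Now shell $k$ is the inner one. It stays in $\{r\le\frac12+o(1)\}$, while $b(0)\ge\sigma_0>\frac12$, and
\[
\dot b^2=\frac2{\la k^2}+\frac{2+\la}b-\frac{\la^3\ell_0^2}{b^2}+O(e^{-c\sqrt k}).
\]
At the time $-k^{10}$ we get $\frac65k^9\le b\le Ck^9$ and $\dot b=-(\sqrt{2/\la}+o(1))k^{-1}$.

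In both periods the inner shell solves \eqref{VP} by itself. So it agrees with its evolution in Step 1, and the pieces define $g_k$ consistently. Returning to the original units gives (2)--(4).
\end{proof}

By property (1), the times $t_k^\pm$ increase to a limit $T\le2\sum_k\vartheta_k=o(1)$.

\section{Gluing the Distant Shells}\label{sec:glue}

In this section we extend each shell to the times outside $[t_k^-,t_k^+]$. We call shell $k$ \emph{active} on this interval, \emph{incoming} before it, and \emph{outgoing} after it. Incoming and outgoing shells are called \emph{distant}. They will satisfy
\begin{equation}\label{out}
\left\{
\begin{aligned}
&R_k+\tfrac12w_k(t-t_k^+)\le r\le C_1R_k+2w_k(t-t_k^+),\\
&\tfrac12w_k\le u\le2w_k,
\end{aligned}\right.\qquad t\ge t_k^+,
\end{equation}
and
\begin{equation}\label{in}
\left\{
\begin{aligned}
&R_{k-1}+\tfrac12w_k(t_k^--t)\le r\le C_1R_{k-1}+2w_k(t_k^--t),\\
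&\tfrac12w_k\le-u\le2w_k,
\end{aligned}\right.\qquad t\le t_k^- .
\end{equation}

For large $k_0$, the radii $R_k$ decrease, $w_{k+1}\ge8w_k$, and $\mu_{k+1}/R_{k+1}\ge2\mu_k/R_k$. We introduce the locally Lipschitz envelope
\[
\bar m(r)=\sum_{i\ge k_0}\mu_i\min(1,r/R_i)^2\ \ge\ \sum_{i:\,R_i\le r}\mu_i .
\]
It satisfies
\begin{equation}\label{env}
\sup_{r\ge R_k}\frac{\bar m(r)}r+\int_{R_k}^\infty\frac{\bar m(r)}{r^2}\,dr
\le C\sum_{i\ge k_0}\frac{\mu_i}{\max(R_i,R_k)}\le\frac C{\mu_kk^9}.
\end{equation}

\begin{lemma}\label{lem:flight}
Let a particle of $g_k(t_k^+)$ move forwards in time by \eqref{char}, with any function $m$ such that $0\le m\le\bar m$ at the particle whenever $r\ge R_k$. Then \eqref{out} holds. Likewise, \eqref{in} holds for a particle of $g_k(t_k^-)$, $k>k_0$, which moves backwards in time.
\end{lemma}

\begin{proof}
While the particle moves away from the origin, \eqref{env} shows that $u^2$ changes by at most
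\[
\frac{\ell^2}{R_k^2}+2\int_{R_k}^\infty\frac{\bar m}{r^2}\,dr\le Ck^{-7}w_k^2 .
\]
By Proposition \ref{prop:cascade}(4), the particle never turns, and $\frac12w_k\le|u|\le2w_k$. The bounds on $r$ follow by integration.
\end{proof}

\begin{lemma}\label{lem:geometry}
Consider the shells $k_0\le k\le n$ at a time $t$, where either $n=\infty$, or $n<\infty$ and $t\le t_{n+1}^-$. Assume that shell $k$ has mass $\mu_k$, equals $g_k$ if it is active, and satisfies \eqref{out} or \eqref{in} if it is distant. Then the distant shells lie outside the active ones, and the total mass function satisfies $m\le\bar m$ on every distant shell.
\end{lemma}

\begin{proof}
We use the inequalities
\begin{equation}\label{gap}
t_{i+2}^--t_i^+\ge\vartheta_{i+1},\qquad \tfrac12w_j\vartheta_{i+1}>C_1R_i\quad(j\ge i).
\end{equation}
The first is Proposition \ref{prop:cascade}(1). The second holds because $w_i\vartheta_{i+1}\ge ci^{10}R_i$.

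Let $t\in[t_{k+1}^-,t_k^+]$. The active shells lie in $\{r\le C_1R_k\}$. On an outgoing shell $j\le k-1$, we have $r\ge\frac12w_j\vartheta_{j+1}>C_1R_k$. On an incoming shell $j\ge k+2$, we have $r\ge\frac12w_j\vartheta_{k+1}>C_1R_k$.

Let $t\in(t_{k-1}^+,t_{k+1}^-)$. The only active shell lies in $\{r<R_k\}$. The outgoing shells and shell $k+1$ lie in $\{r\ge R_k\}$. For $j\ge k+2$, the previous bound applies. This proves the first claim.

Now let $r$ be the radius of a particle in a distant shell $j$. It suffices to show that $R_i\le r$ for every shell $i$ which has mass inside this radius. If $i\ge j$, then $R_i\le R_j\le r$. If $i<j$ and $t\ge t_i^+$, then shell $i$ lies outside the radius $R_i$, and the claim follows. In the remaining case, $i<j$ and $t<t_i^+$, so shell $j$ is incoming. If $i=j-1$, we use $r\ge R_{j-1}$. If $i\le j-2$, then \eqref{in} and \eqref{gap} give $r\ge\frac12w_j\vartheta_{i+1}>R_i$.
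\end{proof}

The next lemma needs no information on the shells which have not yet left.

\begin{lemma}\label{lem:escape}
Consider a spherically symmetric Lagrangian solution on $[0,\infty)$ made of finitely or infinitely many parts, with masses $\mu_k$, each transported by the flow. Assume that the part $k$ equals $g_k(t_k^+)$ at the time $t_k^+$, for all $k\le K$. Then these parts satisfy \eqref{out} for all $t\ge t_k^+$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $t\ge t_k^+$, each part $i<k$ lies in $\{r\ge R_i\}$. Hence $m(t,r)\le\bar m(r)$ for all $r\ge R_k$, and Lemma \ref{lem:flight} applies.
\end{proof}

\begin{proposition}\label{prop:finite}
For every $n>k_0$ there is a global smooth solution $f^n=\sum_{k=k_0}^nf_k^n$, which is a sum of shells, with the following properties. On $[0,t_{n+1}^-]$, the shell $f^n_k$ equals $g_k$ when it is active, and satisfies \eqref{out} or \eqref{in} when it is distant. For $k<n$ it satisfies \eqref{out} for all $t\ge t_k^+$.
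\end{proposition}

\begin{proof}
Let $m\ge0$ be a Lipschitz function on $[0,t_{n+1}^-]\times[0,\infty)$. For $k_0\le k\le n$, put $h_k=g_k$ at the active times. At the other times, define $h_k$ by transporting $g_k(t_k^-)$ backwards and $g_k(t_k^+)$ forwards, with the force $-\min(m,\bar m)\,x/r^3$. This transport preserves volume. By Lemma \ref{lem:flight}, the $h_k$ satisfy \eqref{out} and \eqref{in}.

Thus the $h_k$ are bounded, and are supported in a compact subset of $\{0<r<\bar R\}$, with bounds independent of $m$. By \eqref{dm}, the mass function $\Phi(m)$ of $\sum_kh_k$ is Lipschitz, with a constant $L_n$ independent of $m$.

Let $\mathcal C$ be the set of $L_n$-Lipschitz functions with values in $[0,\sum_k\mu_k]$ which do not depend on $r$ for $r\ge\bar R$. This set is convex and compact in the uniform norm, and $\Phi$ maps it into itself. The map $\Phi$ is continuous, because the characteristics depend continuously on $m\in\mathcal C$ and the $h_k$ are bounded. Schauder's theorem gives a fixed point $m$. Let $f_k^n$ be the corresponding $h_k$.

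By Lemma \ref{lem:geometry}, $\min(m,\bar m)=m$ on the distant shells, and the active shells feel only each other. Hence every $f_k^n$ is transported by the field of $f^n=\sum_kf_k^n$, starting from the smooth function $g_k(t_k^-)$.

If $m$ is of class $C^{j,1}$, then so are the flow and $f^n$. By \eqref{dm}, $m$ is then of class $C^{j+1,1}$. So $f^n$ is smooth. We continue it beyond $t_{n+1}^-$ as the global smooth solution. The last assertion follows from Lemma \ref{lem:escape}.
\end{proof}

\section{The Limit Solution and Its Energy}\label{sec:limit}

In this section we complete the proof of Theorem \ref{thm:main}.

\subsection{Compactness}

Fix $k$. For $n>k$, the functions $f_k^n$ are bounded by $\|g_k\|_{L^\infty}$. On each bounded time interval they are supported in a fixed compact subset of $\{r>0\}$, where the fields $E^n$ are uniformly bounded. Hence they are weak-$*$ equicontinuous in time. Along a subsequence,
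\[
f_k^n(t)\rightharpoonup f_k(t)\quad\text{weak-$*$ in }L^\infty,\qquad\text{for all }k\text{ and }t\ge0 .
\]
The limit $f_k$ equals $g_k$ at the active times, and satisfies \eqref{out} or \eqref{in} at the other times.

Put $f=\sum_kf_k$ and $f_0=f(0)$. Since $\sum_k\mu_k<\infty$, the mass functions $m^n$ converge pointwise to the mass function $m$ of $f$. So $E^n\to E$ pointwise, and locally boundedly away from $x=0$. It follows that each $f_k$ solves the linear transport equation with the field $E$ of $f$.

As $m$ is bounded and monotone in $r$, the field $E$ is locally bounded and locally BV in $x\ne0$, uniformly in time. On a bounded time interval, we multiply $\xi$ by a cutoff in $\xi$, and $E$ by a cutoff in $x$, both equal to one near the support of $f_k$. The resulting vector field is bounded, BV and divergence free. By Theorem \ref{thm:BV}, $f_k$ is renormalized and is transported by a measure-preserving flow. Thus its $L^p$ norms equal those of $g_k$. Weak convergence and convergence of the norms now give, for all $1\le p<\infty$,
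\[
f_k^n(t)\to f_k(t)\ \text{ in }L^p,\qquad f_k\in C([0,\infty);L^p).
\]

The shells have disjoint supports, since their ranges of $\ell$ are disjoint. Also
\[
\|g_k\|_{L^p}^p\le\mu_k\|g_k\|_{L^\infty}^{p-1}\le C\la^{k(9-7p)/2}e^{3(p-1)\sqrt k},
\]
which is summable for $p<9/7$. Therefore $f\in C([0,\infty);L^p)$, and $f^n(t)\to f(t)$ in $L^p$, for $1\le p<9/7$. The solution is Lagrangian. Its mass $\sum_k\mu_k=o(1)$ is constant, and its momentum vanishes by symmetry.

On shell $k$ we have $|\xi|\ge\frac12w_k$ at the distant times, and $|\xi|\ge\ell/r\ge c\mu_k^{-1/2}k^{-9}$ at the active times. So only finitely many shells meet a given bounded set of velocities. Summing the equations for $f_k$ and for $\beta(f_k)-\beta(0)$ shows that $f$ is a distributional and a renormalized solution.

By \eqref{in}, only finitely many shells meet a given compact subset of $[0,T)\times\R_x^3$. Hence $m$ is locally Lipschitz for $t<T$. The regularity argument in Proposition \ref{prop:finite} shows that $f$ is smooth on $[0,T)\times\R^6$. Finally \eqref{in} gives $\iint|x|^2f_0\le C\sum_k\mu_k(1+w_k^2)<\infty$.

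\subsection{The Jump of the Energy}

By \eqref{KP}, we can write $\cK(f)=\sum_k\cK_k$ and $\cP(f)=\sum_k\cP_k$, where $\cK_k=\cK(f_k)$ and $\cP_k=\iint\frac mrf_k$. For a distant shell, \eqref{out}, \eqref{in}, \eqref{env} and Lemma \ref{lem:geometry} give
\begin{equation}\label{distant}
\frac1{4k^2}\le\cK_k\le\frac6{k^2},\qquad 0\le\cP_k\le\frac C{k^9}.
\end{equation}
At most two shells are active at a time. They feel only each other, so $\cK_k+\cP_k\le C$ for them by Proposition \ref{prop:cascade}(3). Thus $\cK+\cP$ is bounded uniformly in time.

At time zero, only shell $k_0$ is active. By \eqref{distant} and Proposition \ref{prop:cascade}(5),
\[
\cE(f_0)=-1+o(1).
\]

Fix $t<T$. For each $k$, the contributions of $f_k^n(t)$ to the two energies converge to $\cK_k$ and $\cP_k$. For large $n$, the bound \eqref{distant} holds for $f^n(t)$ and all $k$ with $t_k^->t$. Hence $\cK(f^n(t))\to\cK(f(t))$ and $\cP(f^n(t))\to\cP(f(t))$. Each $f^n$ conserves energy, so $\cE(f(t))=\cE(f_0)$.

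For $t\ge T$, all shells are outgoing, and \eqref{distant} gives
\begin{equation}\label{positive}
\cE(f(t))\ge\sum_{k\ge k_0}\Big(\frac1{4k^2}-\frac C{k^9}\Big)>0 .
\end{equation}
Taking $k_0$ large in terms of $\eta$, we obtain \eqref{jump} and parts (1) and (2) of Theorem \ref{thm:main}.

\subsection{Other Symmetric Solutions}

Let $\tilde f$ be a spherically symmetric Lagrangian solution with datum $f_0$. Almost every particle has $\ell>0$, so its trajectory $\tilde r$ avoids the origin and solves \eqref{char} with the mass function of $\tilde f$. Let $r$ be the trajectory of the same particle in $f$.

Fix $T'<T$, and let $K$ be large, with $t_K^->T'$. By \eqref{out} and \eqref{in}, for $t\le T'$ the shells of $f$ satisfy
\[
r\le C+2w_K(t_K^--t)\quad(k\le K),\qquad r\ge4w_K(t_K^--t)\quad(k>K).
\]
Here $C$ may depend on $T'$, but not on $K$. Accelerations are bounded in $\{r\ge1\}$ for both solutions. So $|\tilde r-r|\le C$ on $[0,T']$ for the particles of the shells $k>K$.

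Since $w_K(t_K^--T')\to\infty$, for large $K$ these particles stay, in both solutions, at least at distance $2$ outside the shells $k\le K$ of $f$. In particular, the shells $k\le K$ of $f$ form a smooth solution on $[0,T']$. The corresponding particles of $\tilde f$ feel only each other as long as $|\tilde r-r|\le1$ for all of them. Lemma \ref{lem:compare}, with $\ve=0$, and continuity in time give $\tilde r=r$ on $[0,T']$ for these particles.

As $K$ and $T'$ are arbitrary, the two solutions have the same field on $[0,T)$. This field is smooth, so $\tilde f=f$ on $[0,T)$.

In particular, shell $k$ of $\tilde f$ equals $g_k(t_k^+)$ at the time $t_k^+<T$. By Lemma \ref{lem:escape}, it satisfies \eqref{out} at all later times. Hence \eqref{distant} and \eqref{positive} hold for $\tilde f$ when $t\ge T$. This proves part (3) and completes the proof of Theorem \ref{thm:main}. \qed

\section{The Role of the Exponent and of the Sign}\label{sec:positive}

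\begin{proof}[Proof of Theorem \ref{thm:positive}]
For (1), we use the standard interpolation inequalities (see \cite{Re07})
\[
\|\rho_g\|_{L^{6/5}}\le C\|g\|_{L^{9/7}}^{3/4}\cK(g)^{1/4},\qquad
\|\rho_g\|_{L^{5/3}}\le C\|g\|_{L^\infty}^{2/5}\cK(g)^{3/5}.
\]
By the Hardy-Littlewood-Sobolev inequality, $\cP(g)\le C\|g\|_{L^{9/7}}^{3/2}\cK(g)^{1/2}$. Conservation of energy and of the $L^{9/7}$ norm then bounds $\cK(f^n(t))$ uniformly.

Split $f^n(t)$ at a level $N$. The $L^{9/7}$ norm of $f^n\one_{f^n>N}$ is independent of time, and tends to zero uniformly in $n$ as $N\to\infty$. So the spatial density of this part is small in $L^{6/5}$. The spatial density of the other part is bounded in $L^{5/3}$ for fixed $N$. Hence the contribution of $\{|x-y|\le\ve\}$ to $\cP(f^n(t))$ tends to zero as $\ve\to0$, uniformly in $n$. Narrow convergence gives $\cP(f^n(t))\to\cP(f(t))$, and likewise at time zero. The claim follows from the lower semicontinuity of $\cK$.

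For (2), the radial equation is $\ddot r=\ell^2/r^3+m/r^2>0$. So $\dot r$ changes sign at most once along each trajectory. Since $\frac d{dt}\frac12|\xi|^2=m\dot r/r^2$, we obtain
\[
\int_0^t\frac m{r^2}|\dot r|\,ds\le\frac12|\xi(0)|^2+\frac12|\xi(t)|^2 .
\]
The right side is integrable with respect to $f_0$.

By Newton's theorem, $\cP(f(t))$ is the integral of $\frac12\max(r(t),r'(t))^{-1}$ over pairs of particles, with respect to $f_0\otimes f_0$. At each time, almost every pair has $r\ne r'$. The last estimate allows us to use Fubini's theorem, which gives
\[
\cP(f(t))-\cP(f_0)=-\iint\int_0^t\frac m{r^2}\dot r\,ds\,f_0=\cK(f_0)-\cK(f(t)).\qedhere
\]
\end{proof}

\appendix
\section{Notions of Solution and Quoted Results}\label{app}

\begin{definition}
Let $0\le f\in L^\infty(0,\infty;L^1(\R^6))$, and let $E$ be its field.
\begin{enumerate}
\item We call $f$ a \emph{distributional} solution if $Ef$ is locally integrable and \eqref{VP} holds in the sense of distributions, with datum $f_0$.
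\item We call $f$ a \emph{renormalized} solution if, for every bounded $\beta\in C^1(\R)$, the function $\beta(f)$ solves the transport equation with field $E$ and datum $\beta(f_0)$ in the sense of distributions.
\item We call $f$ a \emph{Lagrangian} solution if, for every $t\ge0$, the density $f(t)$ is the push-forward of $f_0$ by a measurable map $Z_t=(X_t,\Xi_t)$ with the following property. For $f_0$-almost every $z$, the curve $t\mapsto Z_t(z)$ is locally absolutely continuous, starts at $z$, and solves $\dot X=\Xi$, $\dot\Xi=E(t,X)$.
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{Pf92}, see also \cite{Re07}]
Every $0\le f_0\in C_c^\infty(\R^6)$ launches a unique smooth solution of \eqref{VP}, defined for all $t\in\R$ and compactly supported on bounded time intervals. It is transported by its characteristic flow and conserves energy. It is spherically symmetric if $f_0$ is.
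\end{theorem}

\begin{theorem}[\cite{Am04}]\label{thm:BV}
Let $b$ be a bounded, divergence-free vector field on $(0,\tau)\times\R^6$ which belongs to $L^1(0,\tau;BV_{loc})$. Then $b$ has a measure-preserving flow $Z_t$, whose trajectories solve $\dot Z=b(t,Z)$ for almost every initial point. Every bounded, weak-$*$ continuous distributional solution of $\pa_th+\operatorname{div}(bh)=0$ is renormalized, and $h(t)$ is the push-forward of $h(0)$ by $Z_t$.
\end{theorem}

\end{document}
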